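\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\title{\Large\bf Every Sobolev extension domain has the Kato square root property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Theorem \ref{main} solves Kato's square root problem on Sobolev extension domains. Let $\Omega\subset\R^n$ be a $W^{m,2}$-extension domain, and let $L$ be an elliptic system of order $2m$ on $\Omega$, in divergence form, with bounded measurable complex coefficients. Under the Neumann condition, and under every other local boundary condition, we show that the domain of $\sqrt L$ is the form domain.
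\end{abstract}

\section{Introduction}

Fix integers $n,m,N\ge1$ and an open set $\Omega\subset\R^n$. Sobolev functions take their values in $\C^N$. We collect the derivatives of $u$ into one vector $Du:=(\partial^\gamma u)_{|\gamma|\le m}$, with values in $\C^\nu$, and give $W^{m,2}(\Omega)$ the norm $\|Du\|_2$. A domain $\Omega$ is a \emph{$W^{m,2}$-extension domain} if each $u\in W^{m,2}(\Omega)$ is the restriction of some $U\in W^{m,2}(\R^n)$ with $\|DU\|_2\le C\|Du\|_2$.

A \emph{local boundary condition} is a closed subspace $V\subset W^{m,2}(\Omega)$ that contains $C_c^\infty(\Omega)$ and satisfies $\varphi V\subset V$ for all scalar $\varphi\in C_c^\infty(\R^n)$. The Neumann condition is $V=W^{m,2}(\Omega)$. Other examples are the mixed conditions, with an arbitrary closed set as Dirichlet part, the space $W^{2,2}\cap W_0^{1,2}$ of the hinged plate, and the vector fields tangent to a Lipschitz boundary. Let $A$ be a measurable $\nu\times\nu$ complex matrix function on $\Omega$ such that, for some $0<\lambda\le\Lambda$,
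\begin{equation}\label{ell}
\|A\|_\infty\le\Lambda,\qquad \operatorname{Re}\langle ADu,Du\rangle\ge\lambda\|Du\|_2^2\quad(u\in V).
\end{equation}
The form $\langle ADu,Dv\rangle$ on $V$ defines a maximal accretive operator $L$ in $L^2(\Omega)$. Kato's square root problem asks whether $\dom(\sqrt L)=V$. For boundary value problems the question goes back to Lions \cite{Lions}.

On $\R^n$ the problem was solved by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}, and for systems of any order in \cite{AHMT}. For second order operators, Lipschitz domains were treated in \cite{AT2} and mixed conditions in \cite{AKM,EHT}. In \cite{EHT2} the problem for local boundary conditions was reduced, under geometric assumptions, to a regularity hypothesis on the Laplacian. The closest earlier theorem is due to Bechtel, Egert and Haller-Dintelmann \cite{BEH}. It covers second order systems when the Dirichlet part is Ahlfors--David regular and $\Omega$ is locally uniform near the Neumann part. For the Neumann problem this means an $(\varepsilon,\delta)$-domain, and extension domains need not be of this kind \cite{Yang}. See \cite{A2,BHSTW} for later accounts and \cite{BR} for Robin conditions.\footnote{A second order result on arbitrary domains was announced in arXiv:1902.01101. To our knowledge it was withdrawn, and \cite{BEH} describes that problem as open.}

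Auscher asked for general boundary conditions and for operators of higher order, on smooth or strongly Lipschitz domains \cite[Problems 12 and 13]{A1}. Our theorem answers both questions for all local boundary conditions, and on all extension domains.

\begin{thm}\label{main}
Let $\Omega\subset\R^n$ be a $W^{m,2}$-extension domain, let $V$ be a local boundary condition, and assume \eqref{ell}. Then $\dom(\sqrt L)=V$ and
\[
C^{-1}\|Du\|_2\le\|\sqrt L\,u\|_2\le C\|Du\|_2\qquad(u\in V).
\]
More generally, this holds for a local boundary condition on any open set, provided that for all $u\in V$ and $0<s\le1$ there is $U\in W^{m,2}(\R^n)$ with
\begin{equation}\label{ext}
U|_\Omega=u,\qquad \|U\|_2+s^m\|DU\|_2\le C_0\big(\|u\|_2+s^m\|Du\|_2\big).
\end{equation}
The constant $C$ depends only on $n,m,N,\lambda,\Lambda$ and $C_0$.
\end{thm}

Condition \eqref{ext} holds whenever one extension operator on $V$ is bounded for both the $L^2$-norm and the $W^{m,2}$-norm. Zero extension on $W_0^{m,2}(\Omega)$ is such an operator. So is the operator of \cite[Theorem 1.2]{BBHT}, which is available in the geometry of \cite{BEH}. Thus Theorem \ref{main} contains the square root theorem of \cite{BEH}.

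Our starting point is the idea behind the product theorem of Koskela and Zhu \cite{KZ}. Because an extension domain has the measure density property \cite{HKT}, Shvartsman's extension \cite{Sh} controls the Lebesgue norm and the Sobolev norm at once; see also \cite{FKM}. In \cite{KZ} the Lebesgue bound takes care of the derivatives along the second factor. Here the resolvent parameter takes the place of those derivatives. Our correctors are small in $L^2(\Omega)$ and only bounded in $W^{m,2}(\Omega)$, and \eqref{ext} carries both properties to $\R^n$.

The plan of the proof is the $T(b)$ scheme of \cite{Se,AT1}, with test functions built from the resolvent as in \cite{AHLMT}. However, a general boundary condition penalizes different polynomials to very different degrees, which leads to matrix weights with no regularity at all. We therefore replace the usual stopping time argument by a Bellman function, constructed from the Cayley--Hamilton theorem in Lemma \ref{bellman}. Related earlier results are the matrix Carleson embedding theorem of Culiuc and Treil \cite{CT}, also proved by a Bellman argument, and Ros\'en's $T(b)$ theorem for a Muckenhoupt type class of matrix weights \cite{Ro}. We do not know whether the conclusion of Theorem \ref{main} holds on all John domains.

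\section{Preliminaries}

\subsection{Definitions and preliminary results}

Unless stated otherwise, constants $C$ depend only on the parameters listed in Theorem \ref{main}. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for a two-sided bound. By $V_\loc$ we denote the set of functions $u$ on $\Omega$ with $\varphi u\in V$ for all $\varphi\in C_c^\infty(\R^n)$. Cutting off at infinity shows that $V_\loc\cap W^{m,2}(\Omega)=V$, and that functions of bounded support are dense in $V$.

Recall from \cite[Chapters V and VI]{Kato} that $\dom(L)$ is dense in $V$ and is a core for $\sqrt L$, that $L^*$ is the operator with coefficients $A^*$, and that $(\sqrt L)^*=\sqrt{L^*}$. We also use McIntosh's quadratic estimate \cite{Mc}.

\begin{thm}\label{mcintosh}
If $L$ is an injective maximal accretive operator in a Hilbert space, then, with an absolute constant,
\[
\|\sqrt L\,u\|^2\le C\int_0^\infty\|L(1+\tau L)^{-1}u\|^2\,d\tau\qquad(u\in\dom(L)).
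\]
\end{thm}

A random walk will serve in place of dyadic cubes. Put $t_k:=2^{-k}$ for $k\ge0$, and $\phi(y):=\sum_{i=1}^n(1+y_i^2)^{1/2}$. Let $Y_0,Y_1,\dots$ be independent random vectors in $\R^n$ whose density $\rho$ is a multiple of $e^{-\theta\phi}$. The number $\theta\in(0,1]$ will be fixed in Lemma \ref{solve}. The symbol $\E_{k,x}$ denotes expectation for the walk
\[
X_k=x,\qquad X_{j+1}=X_j+t_jY_j\quad(j\ge k),\qquad X_\infty=\lim_{j\to\infty}X_j.
\]
Then $X_\infty$ has density $\psi_k(\cdot-x)$, where $\psi_k(y)=t_k^{-n}\psi(y/t_k)$, $\psi(y)=\E\rho(y-Y')$ and $Y'=\sum_{i\ge1}2^{-i}Y_i$. The function $\phi$ is $1$-Lipschitz for the $\ell^1$-norm and all its derivatives are bounded. Jensen's inequality gives $\E e^{\theta|Y'|_1}\le(\E e^{\theta|Y_0|_1/2})^2<\infty$. Hence the even function $\psi$ satisfies
\begin{equation}\label{psi}
\psi\approx\rho,\qquad|\partial^\gamma\psi|\le C_\gamma\psi,\qquad\psi(y+h)\le e^{C|h|}\psi(y).
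\end{equation}

For $j\ge k$ we set
\[
\|F\|_{k,x}^2:=\int|F(y)|^2\psi_k(y-x)\,dy,\qquad
[F]_{j,k,x}^2:=\sum_{|\gamma|\le m}t_j^{2|\gamma|-2m}\|\partial^\gamma F\|_{k,x}^2,
\]
and $[F]_{k,x}:=[F]_{k,k,x}$. The integral is over $\R^n$ or $\Omega$, according to where $F$ is defined. Note that $[F]_{j,k,x}$ dominates both $t_j^{-m}\|F\|_{k,x}$ and $\|DF\|_{k,x}$. Let $W_k$ be the space of $F\in W^{m,2}_\loc(\R^n)$ with $\|DF\|_{k,x}<\infty$. It does not depend on $x$, and it grows with $k$.

\emph{Under an expectation, a single subscript $j$ abbreviates the pair $(j,X_j)$.} Conditioning $|F(X_\infty)|^2$ on $X_j$ gives
\begin{equation}\label{tower}
\E_{k,x}\|F\|_j^2=\|F\|_{k,x}^2\qquad(j\ge k).
\end{equation}

The weight $e^{-\theta|y|}$ on $\R$ satisfies the Poincar\'e inequality with constant $4\theta^{-2}$. That inequality passes to products and to comparable weights, so it holds for $\rho$ and for $\psi$. After scaling,
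\begin{equation}\label{poincare}
\|F-\psi_k*F(x)\|_{k,x}\lesssim t_k\|\nabla F\|_{k,x}.
\end{equation}

\subsection{Extension at a given scale}

For $m=1$ the next lemma follows from the two bounds for Shvartsman's operator that are used in \cite{KZ}. As we need only one scale at a time, a cut-off is enough, and this works for all $m$.

\begin{lem}\label{scale}
If $\Omega$ is a $W^{m,2}$-extension domain, then there is $C_0$ such that \eqref{ext} can be satisfied for all $u\in W^{m,2}(\Omega)$ and $0<s\le1$.
\end{lem}

\begin{proof}
Here constants may depend on $\Omega$. By \cite[Theorem 2]{HKT}, $|\Omega\cap B(x,s)|\gtrsim s^n$ for $x\in\Omega$ and $0<s\le1$. Let $U_0$ extend $u$, with $\|DU_0\|_2\lesssim\|Du\|_2$. Consider the cubes $Q$ of a grid of side length $s$ that meet $\Omega$. For each of them $|3Q\cap\Omega|\gtrsim|Q|$. By the Brudnyi--Ganzburg inequality \cite{BG}, this implies $\|q\|_{L^2(3Q)}\lesssim\|q\|_{L^2(3Q\cap\Omega)}$ for polynomials $q$ of degree less than $m$. Apply this to the polynomial in the Poincar\'e inequality of order $m$ for $U_0$ on $3Q$. We get
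\[
\sum_{|\gamma|\le m}s^{|\gamma|}\|\partial^\gamma U_0\|_{L^2(3Q)}
\lesssim\|u\|_{L^2(3Q\cap\Omega)}+s^m\|\nabla^mU_0\|_{L^2(3Q)}.
\]
Choose a smooth $\chi$ that equals $1$ on $\bigcup Q$, vanishes outside $\bigcup3Q$, and satisfies $|\partial^\gamma\chi|\lesssim s^{-|\gamma|}$. Squaring and summing over $Q$ gives \eqref{ext} for $U=\chi U_0$.
\end{proof}

From now on $V$ is a local boundary condition satisfying \eqref{ext}, and \eqref{ell} is in force. Plancherel's theorem shows that the extension in \eqref{ext} obeys
\begin{equation}\label{interp}
\sum_{|\gamma|\le m}s^{2|\gamma|-2m}\|\partial^\gamma U\|_2^2\lesssim s^{-2m}\|u\|_2^2+\|Du\|_2^2.
\end{equation}
In particular, \eqref{interp} holds with $u$ in place of $U$.

\begin{lem}\label{wext}
Let $j\ge k$. Each $u\in V_\loc$ with $\|Du\|_{k,x}<\infty$ has an extension $U\in W_k$ with $[U]_{j,k,x}\lesssim[u]_{j,k,x}$.
\end{lem}

\begin{proof}
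Take real smooth functions $\varphi_i$, supported in cubes of side length $3t_k$ with bounded overlap, such that $\sum\varphi_i^2=1$ and $|\partial^\gamma\varphi_i|\lesssim t_k^{-|\gamma|}$. Extend $\varphi_iu$ to $U_i$ by \eqref{ext} with $s=t_j$, and put $U=\sum\varphi_iU_i$. By \eqref{psi} the weight is comparable to a constant on each cube. The estimate follows from \eqref{interp} and the Leibniz rule.
\end{proof}

The next proof uses the exponential weight method of Davies \cite{Da}.

\begin{lem}\label{solve}
The number $\theta$ can be chosen so that the following holds. Let $j\ge k$ and $F\in W_k$, and let $G:\Omega\to\C^\nu$ and $f:\Omega\to\C^N$ have finite norm $\|\cdot\|_{k,x}$. There is a unique $w$ on $\Omega$ with $\|Dw\|_{k,x}<\infty$, $w-F|_\Omega\in V_\loc$ and
\begin{equation}\label{eq}
t_j^{-2m}\langle w-f,v\rangle+\langle A(Dw-G),Dv\rangle=0
\end{equation}
for all $v\in V$ of bounded support. Moreover,
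\begin{equation}\label{energy}
[w]_{j,k,x}\lesssim[F]_{j,k,x}+\|G\|_{k,x}+t_j^{-m}\|f\|_{k,x}.
\end{equation}
\end{lem}

\begin{proof}
Replacing $(w,G,f)$ by $(w-F,G-DF,f-F)$, we may assume that $F=0$. Put $\eta:=\exp(-\frac\theta2\phi((\cdot-x)/t_k))$, and norm $V$ by $[v]^2:=\sum_{|\gamma|\le m}t_j^{2|\gamma|-2m}\|\partial^\gamma v\|_2^2$. Since $t_j\le t_k\le1$, the Leibniz rule gives
\[
\|\eta^{\pm1}D(\eta^{\mp1}v)-Dv\|_2\le C(n,m)\,\theta\,[v].
\]
By \eqref{ell} and \eqref{interp}, the form
\[
t_j^{-2m}\langle\tilde w,\tilde v\rangle+\langle A\,\eta D(\eta^{-1}\tilde w),\eta^{-1}D(\eta\tilde v)\rangle
\]
is therefore bounded and coercive on $V$ for small $\theta$, uniformly in $j,k,x$. Substitute $w=\eta^{-1}\tilde w$ and $v=\eta\tilde v$ in \eqref{eq}. The equation then says that this form equals a functional of $\tilde v$ whose norm is at most $C(\|\eta G\|_2+t_j^{-m}\|\eta f\|_2)$. The Lax--Milgram lemma finishes the proof, because $\psi_k(\cdot-x)\approx t_k^{-n}\eta^2$.
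\end{proof}

We write $w=\cR_j(F,G,f)$. By uniqueness in the case $k=j$, this function does not depend on $(k,x)$. The map $\cR_j$ is linear, and it depends on $F$ only through $F|_\Omega$ modulo $V_\loc$. Directly from \eqref{eq},
\begin{equation}\label{identities}
\cR_j(F,DF,F)=F|_\Omega,\qquad \cR_j(U,DU,0)=u-(1+t_j^{2m}L)^{-1}u,
\end{equation}
where $U\in W^{m,2}(\R^n)$ is any extension of $u\in V$.

\subsection{Local polynomial approximation}

Let $\mathcal P$ be the space of $\C^N$-valued polynomials of degree at most $m$. A \emph{state} is a pair $z=(p,\xi)\in\mathcal Z:=\mathcal P\times\C^\nu$. No relation between $p$ and $\xi$ is required. We put
\[
|p|_{k,x}:=t_k^{-m}\|p\|_{k,x},\qquad|z|_{k,x}^2:=|p|_{k,x}^2+|\xi|^2.
\]
By scaling and equivalence of norms, $[p]_{k,x}\approx|p|_{k,x}$.

To $H\in W_k$ we attach the state $z^H_{k,x}=(p^H_{k,x},\xi^H_{k,x})$ determined by
\[
\xi^H_{k,x}=\psi_k*DH(x)=\psi_k*Dp^H_{k,x}(x).
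\]
This triangular system has exactly one solution $p^H_{k,x}\in\mathcal P$. The error is measured by
\[
e^H_{k,x}:=t_k^{-m}\|H-p^H_{k,x}\|_{k,x}+\|Dp^H_{k,x}-\xi^H_{k,x}\|_{k,x}.
\]
Along the walk, $\xi_j^H$ is the martingale of conditional expectations of $DH(X_\infty)$. Hence
\begin{equation}\label{mart}
\sup_{j\ge k}\E_{k,x}|\xi_j^H|^2+\E_{k,x}\sum_{j\ge k}|\xi^H_{j+1}-\xi^H_j|^2\le2\|DH\|_{k,x}^2.
\end{equation}
Part (b) below is a weighted form of Dorronsoro's estimate \cite{Do}.

\begin{lem}\label{jets}
For $H\in W_k$ we have:

\smallskip\noindent
{\rm(a)} $|z^H_{k,x}|_{k,x}\lesssim t_k^{-m}\|H\|_{k,x}$ and $[H-p^H_{k,x}]_{k,x}\lesssim\|DH\|_{k,x}$;

\smallskip\noindent
{\rm(b)} $\E_{k,x}\sum_{j\ge k}\big((e^H_j)^2+|p^H_{j+1}-p^H_j|_{j+1}^2\big)\lesssim\|DH\|_{k,x}^2$;

\smallskip\noindent
{\rm(c)} $t_k^{-m}\|\cR_k(H,DH,0)-\cR_k(z^H_{k,x},0)\|_{k,x}\lesssim e^H_{k,x}$.
\end{lem}

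\begin{proof}
Write $(p,\xi)=z^H_{k,x}$ and $R=H-p$.

(a) Integration by parts and \eqref{psi} give $|\psi_k*\partial^\gamma H(x)|\lesssim t_k^{-|\gamma|}\|H\|_{k,x}$. By scaling, $\|p\|_{k,x}\lesssim\sum_{|\gamma|\le m}t_k^{|\gamma|}|\psi_k*\partial^\gamma p(x)|$. This proves the first bound. All derivatives of $R$ up to order $m$ have weighted mean zero, so the second bound follows by iterating \eqref{poincare}.

(b) Put $G=\nabla^{m-1}R$ and $G_i=\psi_i*G$. By \eqref{poincare}, $\|R\|_{k,x}\lesssim t_k^{m-1}\|G\|_{k,x}$. The martingale $G_i(X_i)$, $i\ge k$, starts at $0$ and converges in mean square to $G(X_\infty)$. The entries of $\nabla G_i(X_i)$ are the entries of order $m$ of $\xi^H_i-\xi^H_k$. Apply the Poincar\'e inequality for $\rho$, in the variable $Y_i$, to the $i$th increment. By orthogonality of increments,
\[
\|G\|_{k,x}^2\lesssim\sum_{i\ge k}t_i^2\,\E_{k,x}|\xi^H_{i+1}-\xi^H_k|^2
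\lesssim\sum_{i\ge k}t_i^2\,\E_{k,x}|\xi^H_{i+1}-\xi^H_i|^2.
\]
We use this at $(j,X_j)$ in place of $(k,x)$ and sum over $j$. By \eqref{mart},
\begin{equation}\label{dorr}
\begin{split}
\E_{k,x}\sum_{j\ge k}t_j^{-2m}\|H-p^H_j\|_j^2
&\lesssim\sum_{i\ge j\ge k}4^{j-i}\,\E_{k,x}|\xi^H_{i+1}-\xi^H_i|^2\\
&\lesssim\|DH\|_{k,x}^2.
\end{split}
\end{equation}
By \eqref{tower}, $\E_{k,x}\|H-p^H_j\|_{j+1}^2=\E_{k,x}\|H-p^H_j\|_j^2$. So \eqref{dorr} also bounds the terms $|p^H_{j+1}-p^H_j|^2_{j+1}$. Finally, $Dp$ has mean $\xi$, and its entries of order $m$ are constant. Downward induction on the order, using \eqref{poincare}, gives $\|Dp-\xi\|_{k,x}\lesssim t_k|\xi|$. By \eqref{mart}, the corresponding terms at $(j,X_j)$ have the required square sum.

(c) By linearity and \eqref{identities}, the difference equals
\[
R|_\Omega+\cR_k(0,Dp-\xi,-R).
\]
Now apply \eqref{energy}.
\end{proof}

\subsection{A Bellman function}

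\begin{lem}\label{bellman}
For each integer $d\ge1$ and each $B\ge1$ there is a polynomial $\Phi$ with nonnegative coefficients and the following property. Let $\Pi$ be the orthogonal projection of a Hilbert space $\cK$ onto a subspace $\cH$ of dimension at most $d$. Let $T$ on $\cK$ and $\Gamma$ on $\cH$ be self-adjoint operators with
\[
0\le T\le1,\qquad B^{-1}\le\Gamma\le S:=\Pi T|_{\cH}.
\]
Then, for all $f\in\cK$ and $h=\Pi f$,
\[
\langle(\Gamma^{-1}-S^{-1})h,h\rangle\le\langle\Phi(T)f,f\rangle-\langle\Phi(\Gamma)h,h\rangle.
\]
\end{lem}

\begin{proof}
In this proof constants depend only on $d$ and $B$. Put $K=S-\Gamma$, so that $0\le K\le1$, and define
\[
v_0=f-h,\qquad v_j=(1-\Pi)TS^{j-1}h\quad(j\ge1),\qquad u_j=K^{1/2}\Gamma^jh\quad(j\ge-1).
\]
For $j\ge0$ let $y_{2j}=\|v_j\|$ and $y_{2j+1}=\|u_j\|$. Let $Y=\max_{0\le r\le2d}y_r$. By the Cayley--Hamilton theorem, any fixed power of $S$ is a combination of $1,S,\dots,S^{d-1}$ with bounded coefficients. The same holds for $\Gamma$. It also holds for the power $\Gamma^{-1}$, since $\det\Gamma\ge B^{-d}$. Hence
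\begin{equation}\label{CH}
\|u_{-1}\|+\max_{0\le r\le4d}y_r\le CY.
\end{equation}

Since $TS^{j-1}h=S^jh+v_j$, induction gives $T^rf=S^rh+\sum_{j=0}^rT^{r-j}v_j$. Use this twice, together with $v_j\perp\cH$. With all indices nonnegative, we obtain
\[
\langle T^rf,f\rangle-\langle S^rh,h\rangle=\sum_{i+j\le r}\langle T^{r-i-j}v_i,v_j\rangle.
\]
Next expand $S^r=(\Gamma+K)^r$ according to the first and the last occurrence of $K$:
\[
\langle(S^r-\Gamma^r)h,h\rangle=\sum_{i+j=r-1}\langle u_i,u_j\rangle
+\sum_{i+j\le r-2}\langle K^{1/2}S^{r-2-i-j}K^{1/2}u_i,u_j\rangle.
\]
Each term on the right of these two identities is bounded by some $y_ay_b$ with $a+b\le2r$. Exactly one term has $a=b=r$, and it equals $y_r^2$. All other terms have $\min(a,b)<r$. Adding the identities and using \eqref{CH}, we get
\[
\Delta_r:=\langle T^rf,f\rangle-\langle\Gamma^rh,h\rangle\ge y_r^2-CY\sum_{a<r}y_a\qquad(0\le r\le2d).
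\]
Thus there is $C_1\ge1$ such that, for any $\omega_0\ge\dots\ge\omega_{2d}=1$,
\[
\sum_{r=0}^{2d}\omega_r\Delta_r
\ge\sum_{r=0}^{2d}\omega_ry_r^2-C_1Y\sum_{a<2d}\omega_{a+1}y_a
\ge\frac{Y^2}2-\frac{C_1^2Y^2}2\sum_{a<2d}\frac{\omega_{a+1}^2}{\omega_a}.
\]
The choice $\omega_a=4dC_1^2\omega_{a+1}^2$ makes the right side equal to $Y^2/4$. On the other hand,
\[
\Gamma^{-1}-S^{-1}=\Gamma^{-1}K\Gamma^{-1}-\Gamma^{-1}KS^{-1}K\Gamma^{-1}\le\Gamma^{-1}K\Gamma^{-1}.
\]
So $\langle(\Gamma^{-1}-S^{-1})h,h\rangle\le\|u_{-1}\|^2\le CY^2$, and a large multiple of $\sum_r\omega_r\zeta^r$ serves as $\Phi(\zeta)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first prove a quadratic estimate. Theorem \ref{main} is deduced from it at the end of the section.

\begin{thm}\label{quadratic}
Let $V$ be a local boundary condition on an open set $\Omega$, and assume \eqref{ell} and \eqref{ext}. Then
\[
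\sum_{j\ge0}t_j^{-2m}\|u-(1+t_j^{2m}L)^{-1}u\|_2^2\le C\|Du\|_2^2\qquad(u\in V).
\]
\end{thm}

\begin{proof}
Fix $J\ge1$. We bound the sum over $j<J$, with constants independent of $J$. For a state $z=(p,\xi)$ put
\begin{align*}
\alpha_{k,x}(z)&:=t_k^{-2m}\|\cR_k(p,\xi,0)\|_{k,x}^2,\\
\delta_{k,x}(p)&:=\min\big\{[H]_{k,x}^2:\ H\in W_k,\ (p-H)|_\Omega\in V_\loc\big\}.
\end{align*}
The second quantity is the squared distance from $p$ to a closed subspace of a Hilbert space, so the minimizer exists and is linear in $p$. Both quantities are nonnegative Hermitian forms, and both are at most $C|z|_{k,x}^2$.

A \emph{move} from $z$ at time $k$ is a random state $Z=(P,\Xi)$ that is a Borel function of $Y_k$ and satisfies $\E_{k,x}|Z|_{k+1}^2<\infty$ and $\E\,\Xi=\xi$. By \eqref{psi} this notion does not depend on $x$. For example, if $H\in W_k$, then $z^H_{k+1,X_{k+1}}$ is a move from $z^H_{k,x}$. We define two costs by backward recursion:
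\begin{equation}\label{costs}
\begin{split}
c_{J,x}(z)&:=g_{J,x}(z):=\delta_{J,x}(p)+|\xi|^2,\\
c_{k,x}(z)&:=\inf_Z\E_{k,x}\big(|P-p|_{k+1}^2+c_{k+1}(Z)\big),\\
g_{k,x}(z)&:=\alpha_{k,x}(z)+\inf_Z\E_{k,x}\big(|P-p|_{k+1}^2+g_{k+1}(Z)\big).
\end{split}
\end{equation}
The infima are over all moves from $z$.

Minimizing a nonnegative Hermitian form over the fibres of a linear surjection gives another such form. By induction, $c_{k,x}\le g_{k,x}$ are therefore Hermitian forms on $\mathcal Z$. The move $(0,\xi)$ shows that they are at most $C(J)|z|_{k,x}^2$. If $x$ is replaced by $x'$, then by \eqref{psi} and induction all our forms change by a factor of at most $e^{C|x-x'|/t_J}$. Hence they are continuous in $x$, and their null spaces do not depend on $x$.

In the recursion for $c$ the two variables separate:
\begin{equation}\label{kappa}
\begin{split}
c_{k,x}(z)&=\kappa_{k,x}(p)+|\xi|^2,\qquad\kappa_{J,x}=\delta_{J,x},\\
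\kappa_{k,x}(p)&=\E_{k,x}\min_{q\in\mathcal P}\big(|q-p|_{k+1}^2+\kappa_{k+1}(q)\big).
\end{split}
\end{equation}
The minimizer $q$ is unique, linear in $p$ and continuous in $X_{k+1}$. Comparison with $0$ gives $|q|_{k+1}\le2|p|_{k+1}$. So $(q,\xi)$ is a move, and it attains the infimum for $c$. We call it the \emph{optimal move}.

The remaining argument has four steps.

\medskip
\textbf{Step 1}: We prove that
\begin{equation}\label{lower}
\delta_{k,x}(p)+|\xi|^2\lesssim c_{k,x}(z)\qquad(k\le J).
\end{equation}
This compares a Sobolev capacity with a discrete one, in the spirit of \cite{HW}.

Write $\E=\E_{k,x}$. Let $p_k=p,p_{k+1},\dots,p_J$ be the random polynomials produced by successive optimal moves. Then
\[
\kappa_{k,x}(p)=\sum_{j=k+1}^J\epsilon_j^2+\E\,\delta_J(p_J),\qquad\epsilon_j^2:=\E|p_j-p_{j-1}|_j^2.
\]
Round $X_J$ to a point $y'$ of $t_J\mathbb Z^n$, and let $H_J$ be the minimizer for $\delta_{J,y'}(p_J)$. This choice is measurable. It satisfies $(p_J-H_J)|_\Omega\in V_\loc$ and, by \eqref{psi}, $[H_J]_{J,X_J}^2\lesssim\delta_{J,X_J}(p_J)$.

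For a random function $G$ determined by $X_k,\dots,X_j$, set
\[
M_jG(y):=\psi_k(y-x)^{-1}\,\E\big(\psi_j(y-X_j)G(y)\big).
\]
Given $X_k,\dots,X_{j-1}$, the conditional mean of $\psi_j(y-X_j)$ is $\psi_{j-1}(y-X_{j-1})$. Hence $M_j1=1$ and $M_jp_{j-1}=M_{j-1}p_{j-1}$. The Leibniz rule, \eqref{psi} and the Cauchy--Schwarz inequality give
\begin{equation}\label{M}
\|\partial^\gamma M_jG\|_{k,x}^2\lesssim\sum_{\gamma'\le\gamma}t_j^{2|\gamma'|-2|\gamma|}\,\E\|\partial^{\gamma'}G\|_j^2\qquad(|\gamma|\le m+1).
\end{equation}
Put
\[
h_j:=M_j(p_j-p_{j-1}),\qquad H:=M_JH_J-\sum_{j=k+1}^Jh_j.
\]
The sum telescopes, so $p-H=M_J(p_J-H_J)$. The restriction of $\psi_J(\cdot-X_J)(p_J-H_J)$ to $\Omega$ is an integrable random element of $V$, and so its mean lies in $V$. Thus $(p-H)|_\Omega\in V_\loc$, and $\delta_{k,x}(p)\le[H]_{k,x}^2$.

By \eqref{M},
\[
[M_JH_J]_{k,x}^2\le[M_JH_J]_{J,k,x}^2\lesssim\E\,\delta_J(p_J),\qquad
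\|\partial^\gamma h_j\|_{k,x}\lesssim t_j^{m-|\gamma|}\epsilon_j
\]
for $|\gamma|\le m+1$. If $|\gamma|<m$, it follows that $t_k^{|\gamma|-m}\sum_j\|\partial^\gamma h_j\|_{k,x}\lesssim(\sum_j\epsilon_j^2)^{1/2}$. If $|\gamma|=m$ and $i\le j$, we integrate by parts to take one derivative off $h_j$, and find
\[
\Big|\int\partial^\gamma h_i\cdot\overline{\partial^\gamma h_j}\;\psi_k(\cdot-x)\Big|\lesssim\frac{t_j}{t_i}\,\epsilon_i\epsilon_j=2^{i-j}\epsilon_i\epsilon_j.
\]
Summation gives $[\sum_jh_j]_{k,x}^2\lesssim\sum_j\epsilon_j^2$. Therefore $[H]_{k,x}^2\lesssim\kappa_{k,x}(p)$, which proves \eqref{lower}.

\medskip
\textbf{Step 2}: We prove that there is a constant $B$ with
\begin{equation}\label{testing}
g_{k,x}\le B\,c_{k,x}\qquad(k\le J).
\end{equation}
Fix $k<J$ and $x$. Let $z=(p,\xi)$ be a state, let $l\ge0$ be an integer, and put $i=k+l$. Let $H_0\in W_k$ satisfy $(p-H_0)|_\Omega\in V_\loc$, and put $\mu=[H_0]_{i,k,x}+|\xi|$. We claim that there is a state $z'$ with
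\begin{equation}\label{claim}
|z'|_{k,x}^2\lesssim4^{-ml}\mu^2,\qquad g_{k,x}(z-z')\lesssim4^{ml}\mu^2,
\end{equation}
where the constants do not depend on $l$.

Consider the corrector
\[
w:=\cR_i(p,\xi,0)=\cR_i(H_0,\xi,0).
\]
By \eqref{energy}, $[w]_{i,k,x}\lesssim\mu$. Extend $w-H_0|_\Omega$ by Lemma \ref{wext} at scale $t_i$, and add $H_0$. This gives $H\in W_k$ with $H|_\Omega=w$ and the two simultaneous bounds
\begin{equation}\label{both}
\|H\|_{k,x}\lesssim t_i^m\mu,\qquad\|DH\|_{k,x}\lesssim\mu.
\end{equation}
Take $z'=z^H_{k,x}$. The first half of \eqref{claim} follows from Lemma \ref{jets}(a).

For the second half, we follow the moves $z-z^H_j$ in \eqref{costs}:
\begin{equation}\label{follow}
g_{k,x}(z-z')\le\E_{k,x}\Big(\sum_{j=k}^{J-1}\big(\alpha_j(z-z^H_j)+|p^H_{j+1}-p^H_j|_{j+1}^2\big)+c_J(z-z^H_J)\Big).
\end{equation}
By Lemma \ref{jets}(b) and \eqref{both}, the increments contribute at most $C\mu^2$. Since $(p-H)|_\Omega\in V_\loc$, the function $H-p^H_J$ is a competitor for $\delta_J(p-p^H_J)$. Hence Lemma \ref{jets}(a), \eqref{tower} and \eqref{mart} give $\E_{k,x}c_J(z-z^H_J)\lesssim\mu^2$.

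It remains to bound the terms $\alpha_j$. Put $w_j:=\cR_j(p-H,\xi-DH,0)$. By Lemma \ref{jets}(c) and \eqref{tower},
\[
\E_{k,x}\alpha_j(z-z^H_j)\lesssim t_j^{-2m}\|w_j\|_{k,x}^2+\E_{k,x}(e^H_j)^2.
\]
The equation for $w$ reads $\langle A(\xi-Dw),Dv\rangle=t_i^{-2m}\langle w,v\rangle$. Together with $(p-H)|_\Omega\in V_\loc$, it shows that
\[
w_j=\cR_j\big(0,0,(t_j/t_i)^{2m}w\big).
\]
So \eqref{energy} and \eqref{both} give $t_j^{-m}\|w_j\|_{k,x}\lesssim(t_j/t_i)^m\mu$. The squares of these bounds, summed over $j\ge k$, are at most $C4^{ml}\mu^2$. Lemma \ref{jets}(b) takes care of the errors $e^H_j$. Inserting all this in \eqref{follow} completes the proof of \eqref{claim}.

Let $\beta<\infty$ be the least number with $g_{k,x}\le\beta|\cdot|_{k,x}^2$ on $\mathcal Z$. The move $Z=0$ gives $g_{k,x}(p,0)\lesssim|p|_{k,x}^2$. Applying \eqref{claim} to the state $(0,\xi)$, with $H_0=0$, gives
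\[
g_{k,x}(0,\xi)\lesssim(4^{ml}+4^{-ml}\beta)|\xi|^2.
\]
Hence $\beta\le C(4^{ml}+4^{-ml}\beta)$, and a fixed large $l$ yields $\beta\lesssim1$.

Now let $z$ be arbitrary. Use \eqref{claim} with $l=0$ and with the minimizer $H_0$ for $\delta_{k,x}(p)$. Then
\[
g_{k,x}(z)\le2g_{k,x}(z-z')+2\beta|z'|_{k,x}^2\lesssim\delta_{k,x}(p)+|\xi|^2,
\]
and \eqref{testing} follows from \eqref{lower}.

\medskip
\textbf{Step 3}: We turn \eqref{testing} into an inequality valid for every move.

Let $\mathcal Z_k$ be the quotient of $\mathcal Z$ by the null space of $c_{k,x}$, and let $\langle\cdot,\cdot\rangle_{k,x}$ be the inner product that $c_{k,x}$ induces on it. Since $c_{k,x}\le g_{k,x}\le Bc_{k,x}$, there is a self-adjoint operator $\Gamma_{k,x}$ on this space with
\[
g_{k,x}(z)=\langle\Gamma_{k,x}^{-1}z,z\rangle_{k,x},\qquad B^{-1}\le\Gamma_{k,x}\le1.
\]
It depends continuously on $x$. Take $\Phi$ from Lemma \ref{bellman} with $d=\dim\mathcal Z$, and put
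\[
b_{k,x}(z):=\langle\Phi(\Gamma_{k,x})z,z\rangle_{k,x}.
\]
Then $0\le b_{k,x}\le\Phi(1)c_{k,x}$. We claim that, for $k<J$ and every move $Z=(P,\Xi)$ from $z$,
\begin{equation}\label{onestep}
\alpha_{k,x}(z)\le\E_{k,x}\big(\Phi(1)|P-p|_{k+1}^2+b_{k+1}(Z)\big)-b_{k,x}(z).
\end{equation}

Let $\cK$ be the Hilbert space of Borel functions $(Q,Z)$ of $Y_k$, with values in $\mathcal P\times\mathcal Z_{k+1}$, for which
\[
\|(Q,Z)\|^2:=\E_{k,x}\big(|Q|_{k+1}^2+c_{k+1}(Z)\big)<\infty.
\]
The operator $T(Q,Z):=(Q,\Gamma_{k+1,X_{k+1}}Z)$ is self-adjoint on $\cK$, and $B^{-1}\le T\le1$. A move $Z$ from $z$ defines the vector $f:=(P-p,Z)\in\cK$. Let $\iota z$ be the vector of the optimal move. Then $\iota$ is linear and $\|\iota z\|^2=c_{k,x}(z)$. So $\iota$ identifies $\mathcal Z_k$ isometrically with a subspace $\cH\subset\cK$, and we regard $\Gamma:=\Gamma_{k,x}$ as an operator on $\cH$. Define $\Pi$ and $S$ as in Lemma \ref{bellman}.

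By minimality, $\cH$ is orthogonal to the vectors of all moves from $0$. The difference $f-\iota z$ is such a vector. Hence $h:=\Pi f=\iota z$ for every move from $z$. With $v=S^{-1}h$ we obtain
\begin{align*}
\E_{k,x}\big(|P-p|_{k+1}^2+g_{k+1}(Z)\big)=\langle T^{-1}f,f\rangle
&\ge2\operatorname{Re}\langle f,v\rangle-\langle Tv,v\rangle\\
&=\langle S^{-1}h,h\rangle.
\end{align*}
Taking the infimum over the moves in \eqref{costs}, we find
\[
0\le\alpha_{k,x}(z)\le\langle(\Gamma^{-1}-S^{-1})h,h\rangle.
\]
As $z$ is arbitrary, $\Gamma\le S$. Lemma \ref{bellman} now applies, and its conclusion gives \eqref{onestep}.

\medskip
\textbf{Step 4}: We apply \eqref{onestep} to the states of a given function.

Let $u\in V$, and let $U$ be its extension from \eqref{ext} with $s=1$. Use \eqref{onestep} along the moves $z^U_j$ and sum over $j<J$. The terms $b_j$ telescope, so
\[
\E_{0,x}\sum_{j<J}\alpha_j(z^U_j)\le\Phi(1)\,\E_{0,x}\Big(\sum_{j<J}|p^U_{j+1}-p^U_j|_{j+1}^2+c_J(z^U_J)\Big).
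\]
Since $U|_\Omega\in V$, the function $p^U_J-U$ is a competitor for $\delta_J(p^U_J)$. By Lemma \ref{jets}(a),(b), \eqref{tower} and \eqref{mart}, the right side is at most $C\|DU\|_{0,x}^2$. Then \eqref{identities}, \eqref{tower} and Lemma \ref{jets}(b),(c) give
\begin{align*}
\sum_{j<J}t_j^{-2m}\|u-(1+t_j^{2m}L)^{-1}u\|_{0,x}^2
&\lesssim\E_{0,x}\sum_{j<J}\big(\alpha_j(z^U_j)+(e^U_j)^2\big)\\
&\lesssim\|DU\|_{0,x}^2.
\end{align*}
Integration over $x\in\R^n$ removes the weight. Since $\|DU\|_2\lesssim\|Du\|_2$, letting $J\to\infty$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{scale} it suffices to prove the second assertion. Let $u\in\dom(L)$. If $\tau\ge1$, then $\|L(1+\tau L)^{-1}u\|_2\le2\tau^{-1}\|u\|_2$. If $t_{j+1}^{2m}\le\tau\le t_j^{2m}$, then $(1+t_j^{2m}L)(1+\tau L)^{-1}$ has norm at most $2\cdot4^m$, and so
\[
\|L(1+\tau L)^{-1}u\|_2\lesssim t_j^{-2m}\|u-(1+t_j^{2m}L)^{-1}u\|_2.
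\]
Theorems \ref{mcintosh} and \ref{quadratic} therefore give $\|\sqrt L\,u\|_2\lesssim\|Du\|_2$. Since $\dom(L)$ is dense in $V$ and $\sqrt L$ is closed, $V\subset\dom(\sqrt L)$ and the bound holds on $V$.

The same argument applies to $L^*$. Hence, for $u\in\dom(L)$,
\[
\lambda\|Du\|_2^2\le|\langle Lu,u\rangle|=|\langle\sqrt L\,u,\sqrt{L^*}\,u\rangle|\lesssim\|\sqrt L\,u\|_2\|Du\|_2.
\]
As $\dom(L)$ is a core for $\sqrt L$ and $V$ is complete, we conclude that $\dom(\sqrt L)\subset V$ and $\|Du\|_2\lesssim\|\sqrt L\,u\|_2$ on $V$.
\end{proof}

\end{document}
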